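\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\maE{\mathcal E}
\def\maS{\mathcal S}
\def\ep{\epsilon}
\def\Ind{\operatorname{Ind}}
\def\Inv{\operatorname{Inv}}
\def\Cl{\operatorname{Cl}}
\def\sgn{\operatorname{sgn}}
\def\Ker{\operatorname{Ker}}
\def\av{\operatorname{av}}

\begin{document}

\title{The Higson-Roe structure group and invertible Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benameur and Roy gave a geometric model for an $\ell^2$ version of the Higson-Roe structure group, and deduced that the Cheeger-Gromov rho invariant extends to a morphism on the maximal structure group. We prove that the structure group $\maS_1(\Gamma)$ itself, maximal or reduced, is a bordism group of invertible spin$^c$ Dirac operators, for every countable group $\Gamma$. The cycles carry no perturbation, no auxiliary bundle and no real parameter. Hence every value of the $\ell^2$ relative eta morphism is attained by a Dirac operator, and the morphism extends modulo $\Z$ to the reduced group. We also prove that a closed connected spin manifold of dimension at least three has a metric whose Dirac operator is invertible on the universal cover if and only if its reduced Rosenberg index vanishes.
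\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The eta invariant $\eta(D)$ of a Dirac operator on a closed odd dimensional manifold $M$ is the boundary term in the index formula of Atiyah, Patodi and Singer \cite{APS}. Given a Galois $\Gamma$-covering of $M$, Cheeger and Gromov \cite{CG} defined its $\ell^2$ counterpart for the lifted operator $\widetilde D$. The difference
$$
\rho_{(2)}(M)=\eta_{(2)}(\widetilde D)-\eta(D)
$$
is the Cheeger-Gromov rho invariant. It is stable under deformation as long as the two operators remain invertible.

Higson and Roe \cite{HR} placed invariants of this kind in an exact sequence. If $A$ is the maximal or the reduced $C^*$-algebra of $\Gamma$, it reads
\begin{equation}\label{HRseq}
K_0(B\Gamma)\xrightarrow{\ \mu\ }K_0(A)\xrightarrow{\ \partial\ }\maS_1(\Gamma;A)\longrightarrow K_1(B\Gamma)\xrightarrow{\ \mu\ }K_1(A),
\end{equation}
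where $\mu$ is the assembly map. A Dirac operator which is invertible with coefficients in $A$ has a class $\varrho(M)$ in the structure group $\maS_1(\Gamma;A)$. In \cite{BR}, Benameur and Roy mapped the maximal structure group to an $\ell^2$ structure group, and described the latter by cycles consisting of a Dirac operator and a real number. This gave them a morphism
$$
\xi_{(2)}:\maS_1(\Gamma;C^*\Gamma)\longrightarrow\R,
$$
and new proofs of Keswani's theorems \cite{Kes} for groups with bijective maximal assembly map.

The geometric group of \cite{BR} is an extension of $K_1(B\Gamma)$ by $\R$, and it retains only one real number from $K_0(A)$. Models for the whole structure group were given by Deeley and Goffeng \cite{DG1,DG3}, using manifolds with boundary that carry bundles of $A$-modules. One can also represent structure classes by Dirac operators that have been made invertible by a non-local smoothing perturbation \cite{PS16,DG3}. In these descriptions, the $K$-theory of $A$ is built into the cycles. Our purpose is to show that it is already produced by Riemannian geometry.

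\medskip

We now state the results. Let $\maS_1^{geo}(\Gamma;A)$ be the group generated by the closed odd dimensional spin$^c$ manifolds over $B\Gamma$ whose Dirac operator is invertible with coefficients in $A$. The relations are bordism through invertible operators and two product relations, see Definition \ref{geo}.

\medskip\noindent
{\bf Theorem \ref{Main}.} {\em For every countable group $\Gamma$, and for both the maximal and the reduced completion, $\varrho:\maS_1^{geo}(\Gamma;A)\to\maS_1(\Gamma;A)$ is an isomorphism.}
\medskip

The existence of $\xi_{(2)}$ then follows directly from the index theorems for manifolds with boundary. We obtain in addition that $\xi_{(2)}$ is the only morphism with $\xi_{(2)}(\varrho(M))=\frac12\rho_{(2)}(M)$, that all its values are of this form, and that it extends modulo $\Z$ to the reduced structure group (Theorem \ref{Eta}).

The proof also works over the reals, in all dimensions, and on a fixed manifold. There the metric is the only variable.

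\medskip\noindent
{\bf Theorem \ref{Metrics}.} {\em Let $M$ be a closed connected spin manifold of dimension $n\geq3$, let $\pi_1M\to\Gamma$ be onto, and let $A$ be the maximal or the reduced real $C^*$-algebra of $\Gamma$. Call a metric invertible if its Dirac operator with coefficients in $A$ is invertible.
\begin{enumerate}
\item $M$ has an invertible metric if and only if $\Ind(M)=0$ in $KO_n(A)$.
\item Two invertible metrics are concordant if and only if their index difference in $KO_{n+1}(A)$ vanishes.
\item If $\Ind(M)=0$, then for every $j\geq0$, every element of $KO_{n+j+1}(A)$ is the index of a family of invertible metrics on $M$ parametrized by $S^j$.
\end{enumerate}}
\medskip

For the trivial group, (1) is due to Ammann, Dahl and Humbert \cite{ADH}, following B\"ar and Dahl \cite{BD}. Concordance of invertible metrics was studied in that case by Dahl \cite{Dahl} and by Dahl and Gro\ss e \cite{DGr}. With positive scalar curvature in place of invertibility, (1) is the Gromov-Lawson-Rosenberg conjecture, which is false \cite{Sch}. Theorem \ref{Sequence} below is the analogue for invertible metrics of a conjecture of Stolz \cite{Sto}. We prove nothing about positive scalar curvature itself. One consequence of (3) is that the vanishing of $\rho_{(2)}$ for invertible operators, obtained in \cite{BR} from the assembly hypothesis, fails for every nontrivial torsion free group with property (T), see Corollary \ref{Kazhdan}.

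The main construction joins flat tori by thin conformal necks. The parallel spinors of the tori form a free module, and each neck contributes one monomial to a matrix over the group ring acting on this module. Every odd self-adjoint matrix arises in this way. Attaching such a network to a given manifold has the same effect on invertibility as a finite rank perturbation of its Dirac operator. The idea of simulating a matrix by thin tubes goes back to Colin de Verdi\`ere \cite{CdV}, for the Laplacian. The use of unique continuation with $C^*$-algebra coefficients is borrowed from \cite{XY} and \cite[Appendix C]{BR}.

Section \ref{Background} fixes the notation. Section \ref{Networks} contains the analysis of the networks. Theorem \ref{Main} is proved in Section \ref{Geometric} and applied to eta invariants in Section \ref{Morphism}. Section \ref{Corollaries} deals with metrics on a fixed manifold. Appendix \ref{FiniteRank} treats finite rank perturbations, and Appendix \ref{SurgeryApp} adapts the surgery theorem of \cite{ADH} to coverings.

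\section{Background on Dirac operators for coverings}\label{Background}

Let $\Gamma$ be a countable group, let $\K$ be $\R$ or $\C$, and let $A$ be the maximal or the reduced $C^*$-algebra of $\Gamma$ over $\K$. A \emph{$\Gamma$-manifold} is a compact Riemannian manifold $X$ with a map to $B\Gamma$. It carries a spin structure if $\K=\R$, and a spin$^c$ structure with a connection if $\K=\C$. All data are products near $\partial X$, and we attach a half-cylinder to $\partial X$ before doing any analysis.

Let $n=\dim X$, and let $\Cl_n$ be the Clifford algebra over $\K$, with $e_i^2=-1$ and $e_i^*=-e_i$. Put $B=\Cl_n\otimes A$. We write $D_X$ for the $\Cl_n$-linear Dirac operator twisted by the Mishchenko bundle. It is an odd self-adjoint regular operator on a graded Hilbert $B$-module $\maE_X$. We call $X$ \emph{invertible} if $D_X$ has a bounded inverse. For the reduced algebra, this means that $0$ is not in the $L^2$ spectrum of the Dirac operator of the covering. We denote by $\Pi B$ the module $B$ with the opposite grading. Left multiplication by $e_1$ identifies $\Pi B$ with $B$.

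A self-adjoint regular operator $T$ is \emph{Fredholm} if $\varphi(T)$ is compact for all continuous $\varphi$ supported in some neighbourhood of $0$. This property is stable under compact perturbations. A Dirac operator on a complete manifold is Fredholm if it is bounded below on the sections supported outside a compact set, see \cite{HPS}. So if $\partial X$ is invertible or empty, there is an index
$$
\Ind(X)\in KK(\K,B)=K_n(A).
$$
For $\K=\R$, the letter $K$ denotes real $K$-theory. We use the following standard facts.

\begin{itemize}
\item[(I1)] $\Ind(X)$ does not depend on the metric and the connection in the interior. It vanishes if $X$ is invertible, changes sign with the orientation, and is additive under gluing along boundary components \cite{Bun}. For closed $X$ it is a bordism invariant, namely the image under $\mu$ of the $K$-homology class of $X$.
\item[(I2)] A continuous family of odd Fredholm operators over the closed ball $\mathbb B^{j+1}$, invertible on the boundary sphere, has an additive and homotopy invariant index in $K_{n+j+1}(A)$. For a path of Dirac operators on a closed manifold $M$, this \emph{index difference} equals $\Ind(M\times[0,1])$ up to a universal sign \cite{LP,Bug}.
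\item[(I3)] Every element of $K_{n+j+1}(A)$ is the index of such a family of odd self-adjoint matrices in $M_k(B)$, for some even $k$. This is Van Daele's description of $K$-theory \cite{vD,Roe}.
\end{itemize}

For a representation $\pi$ of $A$ on a complex Hilbert space $\mathcal H$, let $T_\pi$ be the operator induced by $T$ on $\maE\otimes_\pi\mathcal H$. Here $\maE$ is viewed as an $A$-module. For $T=D_X$, this is the Dirac operator twisted by a flat Hilbert bundle.

\begin{lemma}\label{Kernel}
A self-adjoint Fredholm operator $T$ is invertible if and only if $T_\pi$ is injective for every $\pi$.
\end{lemma}

\begin{proof}
Necessity is clear. For the converse we may complexify. Suppose that $0$ is in the spectrum. Choose $0\leq\varphi\leq1$, equal to $1$ only at $0$, with $\varphi(T)$ compact. Some state on the compact operators of $\maE$ takes the value $1$ on $\varphi(T)$. By Morita equivalence, its GNS space is of the form $\maE\otimes_\pi\mathcal H$. The cyclic vector is fixed by $\varphi(T_\pi)$, so it lies in $\Ker T_\pi$.
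\end{proof}

A \emph{flat ball} in $X$ is a Euclidean ball on which the spin$^c$ connection, if any, is trivial. We trivialize the spinor bundle and the covering over it, so that sections are $B$-valued functions and $D_X=\sum e_i\partial_i$. A \emph{bump} at a point $p$ of a flat ball is a smooth function $\beta_p\geq0$ of integral one, radial about $p$ and supported in that ball. We view it as an operator $\beta_p:B\to\maE_X$, with adjoint $\beta_p^*\psi=\int\beta_p\psi$. If $\psi$ is a harmonic spinor on the flat ball, the mean value property gives $\beta_p^*\psi=\psi(p)$.

\begin{lemma}\label{Points}
Suppose that $\partial X$ is invertible or empty, and that each component of $X$ contains a flat ball. There are points $p_1,\dots,p_m$ in these balls such that $D_X^2+\sum_j\beta_{p_j}\beta_{p_j}^*$ is invertible for every choice of bumps.
\end{lemma}

\begin{proof}
Take a dense sequence $(p_j)$ in the balls, a bump at each point, and $c_j>0$ such that $\sum c_j\beta_{p_j}\beta_{p_j}^*$ converges in norm. In any representation, the kernel of $D_X^2+\sum c_j\beta_{p_j}\beta_{p_j}^*$ consists of the harmonic spinors vanishing at every $p_j$. Unique continuation, applied to their components in local flat trivializations, shows that this kernel is zero. By Lemma \ref{Kernel} the operator is invertible, and it remains so when the sum is truncated at a large $m$. Hence, in any representation, a square integrable harmonic spinor vanishing at $p_1,\dots,p_m$ is zero. Now apply Lemma \ref{Kernel} again.
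\end{proof}

\section{Networks of flat tori}\label{Networks}

In this section $n\geq2$. Let $\omega$ be the volume of $S^{n-1}$ and put $G(x)=x/(\omega|x|^n)$, a $\Cl_n$-valued function. Then $\sum e_i\partial_iG=-\delta_0$.

\subsection{Conformal necks}

A \emph{label} is an element $s=\zeta v_1\cdots v_l\otimes\gamma$ of $B$, where $l$ is odd, the $v_i\in\R^n$ are unit vectors, $\zeta\in\K$ has modulus one and $\gamma\in\Gamma$. It is an odd unitary, and $\sigma(v)=-svs^{-1}$ is an orientation reversing isometry of $\R^n$. Every odd element of $\Cl_n\otimes\K\Gamma$ is a linear combination of labels with positive coefficients.

Take two disjoint flat balls with centres $p$, $\bar p$ and coordinates $x$, $y$. The \emph{neck} with label $s_p=s$ and small radius $r_p=r$ is obtained by removing neighbourhoods of the centres and identifying the two resulting annuli by
$$
y=r^2\sigma^{-1}x/|x|^2 .
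$$
This map is conformal and preserves the orientation. We glue the spin or spin$^c$ structures and the coverings by the transition function $\frac{x}{|x|}s$. Its inverse is $\frac{y}{|y|}s^*$, so the same neck seen from $\bar p$ has label $s_{\bar p}=s^*$ and radius $r_{\bar p}=r$. Topologically, we have performed a $0$-surgery over $B\Gamma$.

The new manifold has a natural conformal class. We choose a metric in this class, depending smoothly on $r$, which differs from the old one only near the necks. Harmonic spinors are conformally covariant, of weight $(n-1)/2$. So a harmonic spinor on the new manifold is a harmonic spinor for the old metric whose expressions $\psi_p$, $\psi_{\bar p}$ on the two annuli satisfy
\begin{equation}\label{Kelvin}
\psi_p(x)=\lambda_p\,G(x)\,s_p\,\psi_{\bar p}(y),\qquad \lambda_p=\omega r_p^{n-1}.
\end{equation}

\subsection{The effective operator}

Let $X$ be a possibly empty $\Gamma$-manifold with invertible or empty boundary, and let $p_1,\dots,p_m$ be distinct points in flat balls of $X$. Let $T$ be the union of $k\geq m$ copies $T_1,\dots,T_k$ of $\R^n/\Z^n$, with the translation invariant spin structure and the trivial covering. Then $\Ker D_T=B^k$ consists of the constant sections, and $|D_T|\geq2\pi$ on its orthogonal complement.

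A \emph{network} consists of finitely many necks with distinct feet and weights $t_p=t_{\bar p}>0$, of two kinds.
\begin{itemize}
\item For each $j\leq m$, one neck joins $p_j$ to a point of $T_j$. It has label $s_{p_j}=e_1$ and weight $1$.
\item The other necks have both feet in $T$, and arbitrary labels and weights.
\end{itemize}
Around each foot $p$ we fix a flat ball of radius $3R$, with $R$ allowed to depend on $p$, so that these balls are disjoint. We also fix a bump $\beta_p$ supported in $|x|<R$. For a foot $p\in T_{i(p)}$ and matrix units $E_{ii'}$, define
$$
\Phi u=\sum_{j\leq m}\beta_{p_j}e_1u_j\quad(u\in B^k),\qquad H=\sum_p t_p\,s_p\,E_{i(p)i(\bar p)}\in M_k(B).
$$
The second sum runs over the feet of the necks of the second kind. Every odd self-adjoint matrix $H$ over $\Cl_n\otimes\K\Gamma$ arises in this way: write the entries of $H/2$ as positive combinations of labels and use one neck for each term.

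For small $\ep>0$, let $w$ be the function equal to $1$ on $X$ and to $\ep$ on $T$. Let $N_\ep$ be obtained from $X\sqcup T$ by inserting the necks, with radii given by
$$
\lambda_p=t_p\,w(p)\,w(\bar p).
$$
The metric is changed only in the balls $|x|<R$. Finally, choose one more bump on each torus, supported away from the balls $|x|<3R$. Together these bumps define an operator $\beta:B^k\to\maE_{N_\ep}$.

\begin{proposition}\label{Gluing}
Let $F$ be a finitely generated free graded $B$-module, possibly zero. Let $b:F\to B^k$ and $K=K^*:F\to F$ be odd. Suppose that the first of the operators
$$
L=\begin{pmatrix}D_X&\Phi&0\\ \Phi^*&H&b\\0&b^*&K\end{pmatrix},\qquad
Q_\ep=\begin{pmatrix}D_{N_\ep}&\ep^2\beta b\\ \ep^2b^*\beta^*&\ep^2K\end{pmatrix}
$$
is invertible. Then so is the second, for all small $\ep$. The threshold is uniform when the weights, $b$ and $K$ vary in a compact family on which $L$ is invertible.
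\end{proposition}

\begin{proof}
Let $(\psi,v)$ lie in the kernel of $(Q_\ep)_\pi$. By Lemma \ref{Kernel}, it suffices to show that it vanishes for $\ep$ below a threshold independent of $\pi$. Constants $C$ below are independent of $\ep$ and $\pi$.

We first replace $\psi$ by a smooth spinor on $X\sqcup T$. On the annulus around a foot $p$, the spinor $\psi$ is harmonic. Cauchy's formula gives a unique decomposition $\psi_p=\psi_p^++\psi_p^-$, where $\psi^+_p$ extends harmonically over the ball, and $\psi_p^-$ extends harmonically to the exterior and decays at infinity. The transformation \eqref{Kelvin} exchanges these two types. Therefore
$$
\psi_p^-(x)=\lambda_pG(x)s_p\psi_{\bar p}^+(y)=G(x)c_p+\theta_p(x),\qquad c_p=\lambda_ps_p\psi^+_{\bar p}(0).
$$
For $R\leq|x|\leq2R$ we have $|y|\leq Cr_p^2$. The interior gradient estimate for $\psi_{\bar p}^+$ gives
\begin{equation}\label{theta}
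|\theta_p(x)|\leq C\lambda_pr_p^2\,\|\psi^+_{\bar p}\|_{L^2(|y|<R)}\qquad(R\leq|x|\leq2R).
\end{equation}
Let $\chi$ be a cutoff equal to $0$ for $|x|\leq R$ and to $1$ for $|x|\geq2R$. Define $\hat\psi=\psi$ outside the balls, and
$$
\hat\psi=\psi_p^++(G*\beta_p)c_p+\chi\theta_p
$$
in the ball around $p$. This is smooth, because $G*\beta_p=G$ for $|x|\geq R$. Since $G*\beta_p$ is an odd function of $x$, we have $\beta_p^*\hat\psi=\psi_p^+(0)$. Hence $c_p=\lambda_ps_p\beta_{\bar p}^*\hat\psi$. In the ball around $p$, we have $D\hat\psi=-\beta_pc_p+d\chi\cdot\theta_p$. The equations for $(\psi,v)$ thus become
\begin{gather*}
\Big(D_{X\sqcup T}+\sum_p\lambda_p\beta_ps_p\beta_{\bar p}^*\Big)\hat\psi+\ep^2\beta bv=\sum_pd\chi\cdot\theta_p,\\
b^*\beta^*\hat\psi+Kv=0,
\end{gather*}
where the sums now run over all feet.

Put $\phi=(w\hat\psi,\ep v)$. Divide the first equation by $w$ and multiply the second by $\ep$. We get
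\begin{equation}\label{rescaled}
L_\ep\phi=\Big(\sum_pw(p)^{-1}d\chi\cdot\theta_p,\ 0\Big),
\end{equation}
where
$$
L_\ep=\begin{pmatrix}D_X\oplus\ep^{-2}D_T&0\\0&0\end{pmatrix}+\begin{pmatrix}\sum_pt_p\beta_ps_p\beta_{\bar p}^*&\beta b\\b^*\beta^*&K\end{pmatrix}.
$$
The second summand is bounded and independent of $\ep$. The tori have volume one, so the compression of $L_\ep$ to $\maE_X\oplus\Ker D_T\oplus F$ is exactly $L$. The compression to the orthogonal complement has an inverse of norm $O(\ep^2)$. The Schur complement is therefore $L+O(\ep^2)$, and $\|L_\ep^{-1}\|\leq C$ for small $\ep$.

It remains to estimate the right side of \eqref{rescaled}. We have
$$
|c_{\bar p}|\leq C\lambda_p\|\phi\|/w(p)\leq C\|\phi\|.
$$
On $|y|<R$ we have $\psi_{\bar p}^+=\hat\psi-(G*\beta_{\bar p})c_{\bar p}$, so the norm of $\psi^+_{\bar p}$ there is at most $C\|\phi\|/w(\bar p)$. By \eqref{theta}, the right side of \eqref{rescaled} has norm at most $C\max_pr_p^2\,\|\phi\|$. The radii tend to zero with $\ep$, so $\phi=0$ for small $\ep$. Then all $c_p$ and all $\psi_p^+$ vanish, hence so do the $\psi_p^-$, and $(\psi,v)=0$. All constants are uniform on compact families.
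\end{proof}

\subsection{Filling and realization}

\begin{theorem}\label{Filling}
Let $X$ be a $\Gamma$-manifold of dimension $n\geq2$, with invertible or empty boundary and with $\Ind(X)=0$. Then there is an invertible $\Gamma$-manifold $N$ with the same boundary, which is obtained by $0$-surgeries from the union of $X$ and an even number of flat tori. In particular, $N$ is bordant to $X$ over $B\Gamma$, relative to the boundary.
\end{theorem}

\begin{proof}
Change the metric and the connection in the interior so that each component contains a flat ball. Choose points $p_j$ by Lemma \ref{Points}, and small bumps at these points. Proposition \ref{Matrix} gives an even $k$ and an odd self-adjoint $H\in M_k(B)$ such that $\left(\begin{smallmatrix}D_X&\Phi\\ \Phi^*&H\end{smallmatrix}\right)$ is invertible. Invertibility is an open condition, so we may take $H$ with entries in $\Cl_n\otimes\K\Gamma$. Apply Proposition \ref{Gluing} with $F=0$ to a network realizing $H$. For the last assertion, a reflection identifies the torus with its opposite, so two tori bound a cylinder.
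\end{proof}

\begin{theorem}\label{Realization}
Let $n\geq2$, $j\geq0$ and $x\in K_{n+j+1}(A)$. There are a closed $n$-dimensional $\Gamma$-manifold $N$ and a smooth family of metrics on $N$ over $\mathbb B^{j+1}$, invertible on the boundary sphere, with index $x$. In particular, every element of $K_{n+1}(A)$ is the index of an $(n+1)$-dimensional $\Gamma$-manifold with invertible boundary.
\end{theorem}

\begin{proof}
Represent $x$ by a family $H_z$ as in (I3). After approximation, $H_z$ is a linear combination, with smooth real coefficients, of finitely many matrices $sE_{ii'}+s^*E_{i'i}$, where $s$ is a label. Write each coefficient as a difference of two positive functions, and use one neck with label $s$ and one with label $-s$. Then $H_z$ is realized by a fixed system of necks, with $X=\emptyset$ and with weights depending on $z$.

Take $F=(\Pi B)^k$, $b=1-|z|^2$ and $K=-H_z$. Then
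$$
L_z=\begin{pmatrix}H_z&b\\b&-H_z\end{pmatrix}
$$
has square $H_z^2+b^2$, so it is invertible for all $z$. By Proposition \ref{Gluing}, for small $\ep$ the operators
\begin{equation}\label{family}
Q_z=\begin{pmatrix}D_{N_\ep,z}&\ep^2b\beta\\ \ep^2b\beta^*&-\ep^2H_z\end{pmatrix}
\end{equation}
are invertible for all $z$. For $|z|=1$ they are diagonal, so $D_{N_\ep,z}$ is invertible there.

The families $L_z$ and $Q_z$ have index zero. Scaling their off-diagonal entries to zero does not change them on the boundary sphere. Hence the indices of $(H_z)$ and of $(D_{N_\ep,z})$ both equal minus the index of the family $(-H_z)$ on $F$. This proves the first assertion. The second follows from (I2) with $j=0$.
\end{proof}

\section{Geometric structure groups}\label{Geometric}

\subsection{Bordism of invertible operators}

Let $\Inv_n(\Gamma)$ be the monoid of closed invertible $n$-dimensional $\Gamma$-manifolds under disjoint union, modulo the boundaries of invertible $\Gamma$-manifolds. It is a group, because the cylinder over an invertible manifold is invertible. Let $\Omega_*$ denote spin or spin$^c$ bordism, according to $\K$.

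\begin{theorem}\label{Sequence}
For $n\geq2$ there is an exact sequence
$$
\Omega_{n+1}(B\Gamma)\xrightarrow{\Ind}K_{n+1}(A)\xrightarrow{\ \delta\ }\Inv_n(\Gamma)\longrightarrow\Omega_n(B\Gamma)\xrightarrow{\Ind}K_n(A),
$$
where $\delta(\Ind(W))=[\partial W]$ for every $\Gamma$-manifold $W$ with invertible boundary.
\end{theorem}

\begin{proof}
By Theorem \ref{Realization}, every class is of the form $\Ind(W)$. If $\Ind(W)=\Ind(W')$, Theorem \ref{Filling} applied to $W\sqcup-W'$ shows that $[\partial W]=[\partial W']$. So $\delta$ is a well defined morphism, and it kills the indices of closed manifolds.

Conversely, suppose that $[\partial W]=0$. Then $\partial W\sqcup\partial V\cong\partial V'$ for some invertible $V$ and $V'$. Gluing $W\sqcup V$ to $-V'$ gives a closed manifold of index $\Ind(W)$, by (I1). Exactness at $\Inv_n(\Gamma)$ follows from the definition of $\delta$. Exactness at $\Omega_n(B\Gamma)$ follows from Theorem \ref{Filling} and (I1).
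\end{proof}

From now until the end of Section \ref{Morphism}, we take $\K=\C$, and we use the ordinary ungraded Dirac operator in odd dimensions. Let $P=\C P^1$ with its Dolbeault operator, whose kernel is one dimensional and even. The square of the Dirac operator of a Riemannian product is the sum of the squares of the operators of the factors. So a product is invertible as soon as one factor is.

\begin{definition}\label{geo}
The group $\maS_1^{geo}(\Gamma;A)$ is the quotient of $\bigoplus_{n\ \mathrm{odd}}\Inv_n(\Gamma)$ by the following relations.
\begin{enumerate}
\item $[M\times P]=[M]$ for every invertible $M$.
\item $[M\times Y]=0$ for every closed $\Gamma$-manifold $M$, invertible or not, and every closed spin$^c$ manifold $Y$ whose ordinary Dirac operator is invertible. Here $\dim M+\dim Y$ is odd, and the map to $B\Gamma$ factors through $M$.
\end{enumerate}
We call the products in {\rm(2)} degenerate.
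\end{definition}

\subsection{Geometric versus analytic}

Recall that $\maS_1(\Gamma;A)$ is the direct limit, over finite subcomplexes $Z\subset B\Gamma$, of the $K_0$-groups of the algebras of equivariant pseudolocal operators over $Z$ \cite{HR,BR}. For invertible $M$, the class $\varrho(M)$ is that of the projection $\frac12(1+\sgn D_M)$. It maps to the $K$-homology class of $M$ in \eqref{HRseq}. We use two published results.

The first is the delocalized Atiyah-Patodi-Singer theorem \cite{PS14,PS16,DG3,Zen}. If $W$ is even dimensional with invertible boundary, then, up to a universal sign,
\begin{equation}\label{deloc}
\varrho(\partial W)=\partial(\Ind(W))\quad\text{in }\maS_1(\Gamma;A).
\end{equation}

The second is the theorem of Hopkins and Hovey \cite{HH}, which states that $K_*(B\Gamma)\cong\Omega_*(B\Gamma)\otimes_{\Omega_*}K_*(\mathrm{pt})$. Let $I\subset\Omega_*$ be the graded ideal of spin$^c$ classes of index zero. Since $\Omega_*/I=\Z[P]$, the theorem says that
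\begin{equation}\label{HopHov}
K_*(B\Gamma)\cong\big(\Omega_*(B\Gamma)/I\cdot\Omega_*(B\Gamma)\big)[P^{-1}].
\end{equation}

\begin{lemma}\label{Products}
We have $\varrho(M\times P)=\varrho(M)$ for invertible $M$, and $\varrho$ vanishes on degenerate products.
\end{lemma}

\begin{proof}
We follow the argument for bundle modification in \cite{HR,BR}. Let $Y$ be $P$ or an invertible manifold, and view the spinors on $M\times Y$ as a module over $C(M)$. Write the Dirac operator as $D=D_1+D_2$, where $D_1$ and $D_2$ anticommute and are induced by $D_M$ and $D_Y$. The projection onto $\Ker D_2$ commutes with $D$ and with $C(M)$. On this kernel, $D$ is $D_M$ if $Y=P$. If $Y$ is invertible, the kernel is zero.

On the orthogonal complement, put $J_1=\sgn D$ and $J_2=\sgn D_2$. Then $J_1J_2+J_2J_1=2|D_2||D|^{-1}\geq0$. So $J_1\cos t+J_2\sin t$, for $0\leq t\leq\pi/2$, is a path of invertible self-adjoint pseudolocal operators. The operator $J_2$ has propagation zero over $M$, so its class vanishes by the Eilenberg swindle.
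\end{proof}

\begin{theorem}\label{Main}
For every countable group $\Gamma$, and for both the maximal and the reduced completion, $\varrho:\maS_1^{geo}(\Gamma;A)\to\maS_1(\Gamma;A)$ is an isomorphism.
\end{theorem}

\begin{proof}
The map is well defined by \eqref{deloc} and Lemma \ref{Products}.

Let $a\in\maS_1(\Gamma;A)$. By \eqref{HopHov}, its image in $K_1(B\Gamma)$ is represented by a closed $\Gamma$-manifold of odd dimension at least three. This manifold has index zero, by exactness of \eqref{HRseq}. Theorem \ref{Filling} replaces it by an invertible $N$ with the same $K$-homology class. Then $a-\varrho(N)$ lies in the image of $\partial$. By Theorem \ref{Realization} and \eqref{deloc}, it equals $\varrho(\partial W)$ for some $W$. Thus $\varrho$ is onto.

For injectivity, note first that every homogeneous element of $I$ is represented by an invertible manifold. This is Theorem \ref{Filling} for the trivial group, since $I$ vanishes in degrees $0$ and $1$. So classes in $I\cdot\Omega_*(B\Gamma)$ are represented by unions of degenerate products.

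Every element of $\maS_1^{geo}(\Gamma;A)$ is the class of a single invertible $M$. Suppose that $\varrho(M)=0$. Then the $K$-homology class of $M$ vanishes. By \eqref{HopHov}, after multiplying $M$ by a power of $P$, there is a $\Gamma$-manifold $W$ with $\partial W=M\sqcup-Z$, where $Z$ is a union of degenerate products. By \eqref{deloc} and Lemma \ref{Products}, $\partial(\Ind(W))=0$. By \eqref{HRseq} and \eqref{HopHov}, $\Ind(W)$ is the index of a closed even dimensional $\Gamma$-manifold $V$. Multiplication by $P$ does not change indices, so we may assume that $\dim V=\dim W\geq2$. Theorem \ref{Filling}, applied to $W\sqcup-V$, gives an invertible $\Gamma$-manifold with boundary $M\sqcup-Z$. Hence $[M]=[Z]=0$.
\end{proof}

\section{The Cheeger-Gromov invariant on the structure group}\label{Morphism}

Let $\tau$ be the canonical trace, and let $\tau_{\av}$ be the trace of the trivial representation on $C^*\Gamma$. For a closed odd dimensional $\Gamma$-manifold $M$, let $h(M)$ be the dimension of the kernel of its ordinary Dirac operator. It vanishes if $M$ is invertible over $C^*\Gamma$.

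\begin{theorem}\label{Eta}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item There is a unique morphism $\xi_{(2)}:\maS_1(\Gamma;C^*\Gamma)\to\R$ such that $\xi_{(2)}(\varrho(M))=\frac12\rho_{(2)}(M)$ for all invertible $M$. Its image is exactly the set of these numbers.
\item There is a unique morphism $\bar\xi_{(2)}:\maS_1(\Gamma;C^*_r\Gamma)\to\R/\Z$ such that $\bar\xi_{(2)}(\varrho(M))=\frac12(\rho_{(2)}(M)-h(M))$ for all invertible $M$. Its composite with $\maS_1(\Gamma;C^*\Gamma)\to\maS_1(\Gamma;C^*_r\Gamma)$ is $\xi_{(2)}$ modulo $\Z$.
\item If $\Gamma$ is infinite and has property {\rm(T)}, then $\xi_{(2)}$ itself does not factor through the reduced structure group.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $W$ be even dimensional with invertible boundary. Subtract the $\ell^2$ index formula \cite{Ram} from the ordinary one \cite{APS}. The local terms cancel, and the $\ell^2$ index equals $\tau_*\Ind(W)$, see \cite{PS07}. We get
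\begin{equation}\label{APSdiff}
\tfrac12\big(\rho_{(2)}(\partial W)-h(\partial W)\big)=\operatorname{ind}_{APS}(W)-\tau_*\Ind(W).
\end{equation}
The ordinary index $\operatorname{ind}_{APS}(W)$ is an integer. In the maximal case it equals $\tau_{\av,*}\Ind(W)$. So both expressions in the statement vanish on boundaries of invertible manifolds.

The eta invariant of a product is the eta invariant of the odd dimensional factor times the index of the even dimensional one, and likewise on the covering. Hence $\rho_{(2)}$ is unchanged under multiplication by $P$, as is $h$. For a degenerate product $M\times Y$ we have $h=0$. If $Y$ is even dimensional, its index is zero and both eta invariants vanish. If $M$ is even dimensional, they are equal by Atiyah's $\ell^2$ index theorem. So the two expressions define morphisms on the geometric groups, and (1) and (2) follow from Theorem \ref{Main}.

By \eqref{deloc}, \eqref{APSdiff} and Theorem \ref{Realization}, we have $\xi_{(2)}\circ\partial=\pm(\tau_{\av,*}-\tau_*)$. Under the hypothesis of (3), the Kazhdan projection $p\in C^*\Gamma$ satisfies $\tau_{\av}(p)=1$ and maps to zero in $C_r^*\Gamma$. So $\xi_{(2)}(\partial[p])=\pm1$, while $\partial[p]$ maps to zero in the reduced structure group.
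\end{proof}

The morphism in (1) is the one of \cite{BR}, because the computation of its value in \cite[Section 6.1]{BR} uses only the spectral gap.

\section{Some corollaries}\label{Corollaries}

\subsection{Invertible metrics on a fixed spin manifold}

We now take $\K=\R$. Two invertible metrics on $M$ are \emph{concordant} if they are the boundary metrics of an invertible metric on $M\times[0,1]$.

\begin{lemma}\label{Return}
Let $X$ be a connected spin $\Gamma$-manifold of dimension $n\geq3$, with $\pi_1X\to\Gamma$ onto. Let $N$ be obtained by $0$-surgeries from the union of $X$ and an even number of tori as in Section \ref{Networks}. Then $X$ is obtained from $N$ by interior spin surgeries over $B\Gamma$ of codimension at least two.
\end{lemma}

\begin{proof}
Join each torus to $X$ by an extra $0$-surgery. The result is obtained from the connected sum of $X$ and the tori by the original $0$-surgeries. Since $\pi_1X\to\Gamma$ is onto, we can slide the two feet of each of these into a small ball in such a way that the holonomy along the handle becomes trivial. So the result is $X\#Q$, where $Q$ is a connected sum of the tori and of copies of $S^1\times S^{n-1}$, and the covering is trivial over $Q$.

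The manifold $Q$ is spin null-bordant. For $n\geq3$, a connected spin manifold can be reached from any spin bordant manifold by surgeries of codimension at least two \cite{ADH}. We use such surgeries, away from a ball, to turn $Q$ into $S^n$.
\end{proof}

\begin{theorem}\label{Metrics}
Let $M$ be a closed connected spin manifold of dimension $n\geq3$, let $\pi_1M\to\Gamma$ be onto, and let $A$ be the maximal or the reduced real $C^*$-algebra of $\Gamma$.
\begin{enumerate}
\item $M$ has an invertible metric if and only if $\Ind(M)=0$ in $KO_n(A)$.
\item Two invertible metrics are concordant if and only if their index difference in $KO_{n+1}(A)$ vanishes.
\item If $\Ind(M)=0$, then for every $j\geq0$, every element of $KO_{n+j+1}(A)$ is the index of a family of invertible metrics on $M$ parametrized by $S^j$.
\end{enumerate}
\end{theorem}

In (3), the index is computed by extending the family over the ball, which is possible because the space of all metrics is convex. No base point is prescribed.

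\begin{proof}
The conditions in (1) and (2) are necessary by (I1) and (I2). For sufficiency, apply Theorem \ref{Filling} to $X=M$ or to $X=M\times[0,1]$. Then return from $N$ to $X$ by Lemma \ref{Return}. Proposition \ref{Surgery} preserves invertibility and the boundary metrics at each step.

For (3), take the manifold $N_\ep$ and the invertible family \eqref{family} associated with the given class $x$. Add $M$, with a fixed invertible metric, as a further component. By Lemma \ref{Return}, surgeries of codimension at least two lead from $M\sqcup N_\ep$ to $M$. We may isotope the surgery spheres off the small balls that support the bumps $\beta$. Proposition \ref{Surgery} then gives a family of metrics $g_z$ on $M$ such that \eqref{family}, with $D_{g_z}$ in the upper left corner, is invertible for all $z\in\mathbb B^{j+1}$. As in the proof of Theorem \ref{Realization}, $g_z$ is invertible for $|z|=1$ and the family has index $x$.
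\end{proof}

\subsection{Non-vanishing for torsion free groups}

\begin{corollary}\label{Kazhdan}
Let $\Gamma$ be an infinite group with property {\rm(T)}, possibly torsion free. Let $M$ be as in Theorem \ref{Metrics}, with $n\equiv3\pmod4$ and with vanishing index in $KO_n(C^*\Gamma)$. Then $\rho_{(2)}(M,g)$ is unbounded on the set of metrics $g$ that are invertible over $C^*\Gamma$.
\end{corollary}

\begin{proof}
The Kazhdan projection $p$ is real. Let $x$ be the product of $l[p]$ with a generator of $KO_{n+1}(\R)\cong\Z$. Its complexification is $\pm l[p]$ or $\pm2l[p]$. By Theorem \ref{Metrics}(3) with $j=0$, it is the index difference of two invertible metrics. By \eqref{APSdiff}, their rho invariants differ by at least $2|l|$.
\end{proof}

For example, $M$ may be a connected sum of copies of $S^1\times S^2$ whose fundamental group surjects onto a torsion free subgroup of finite index in $SL_3(\Z)$.

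In the reduced case, $\bar\xi_{(2)}\circ\partial=\pm\tau_*$ modulo $\Z$. The projections recently constructed in \cite{OA1,OA2} therefore show that $\bar\xi_{(2)}$ is nonzero for some torsion free group, and that it takes irrational values for some group. By Theorem \ref{Main}, these values are attained by spin$^c$ Dirac operators that are invertible on the covering.

\appendix

\section{Finite rank perturbations}\label{FiniteRank}

The first step below is the familiar existence of trivializing perturbations, see \cite{LP}. The other two steps put the perturbation in the form produced by a network. We assume $n\geq1$, so that $\Pi B\cong B$.

\begin{proposition}\label{Matrix}
Let $D$ be an odd self-adjoint Fredholm operator of index zero on a countably generated graded Hilbert $B$-module $\maE$. Let $\Phi:B^m\to\maE$ be odd, with $D^2+\Phi\Phi^*$ invertible. There are an even $k\geq m$ and an odd self-adjoint $H\in M_k(B)$ such that
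$$
\begin{pmatrix}D&\Phi\\ \Phi^*&H\end{pmatrix}
$$
is invertible on $\maE\oplus B^k$, where $\Phi$ is extended by zero.
\end{proposition}

\begin{proof}
\emph{Step 1.} Choose an odd continuous function $\chi$, with $\chi(t)/t$ continuous and positive, such that $\chi(D)^2-1$ is compact and $\chi=\pm1$ near $\pm\infty$. The Kasparov cycle $\chi(D)$ is zero in $KK(\K,B)$. After adding a degenerate cycle, it is therefore operator homotopic to a degenerate one \cite[Sections 17 and 18]{Bla}. By the stabilization theorem, we may take the added cycle to be countably many copies of $B\oplus\Pi B$ with the flip $J$.

In the Calkin algebra, homotopic odd self-adjoint involutions are conjugate by an even unitary connected to the identity, and such a unitary lifts. So $\chi(D)\oplus J$ has an odd self-adjoint compact perturbation which is invertible. Approximate the perturbation by one of finite rank. We may then discard all but finitely many copies of $B\oplus\Pi B$, and assume that the vectors involved lie in the domain of $D\oplus J$. Multiply on both sides by $(D/\chi(D))^{1/2}\oplus1$. We obtain an odd self-adjoint operator $C$ of finite rank such that $(D\oplus J)+C$ is invertible.

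Write $C=UV^*+VU^*$, where $U$ and $V$ are odd maps from $(\Pi B)^l$ and $B^l$ respectively. Then $(D\oplus J)+C$ is a Schur complement of the odd operator
$$
\begin{pmatrix}D\oplus J&U&V\\U^*&0&-1\\V^*&-1&0\end{pmatrix}.
$$
Thus there is an invertible odd self-adjoint operator $\left(\begin{smallmatrix}D&\Psi\\ \Psi^*&H'\end{smallmatrix}\right)$ on $\maE\oplus B^{l'}$, with $l'$ even.

\emph{Step 2.} Put $Y=D(D^2+\Phi\Phi^*)^{-1}\Psi$ and $a=\Phi^*(D^2+\Phi\Phi^*)^{-1}\Psi$. These maps are even, $Y$ takes values in the domain of $D$, and $\Psi=DY+\Phi a$. Congruence by $\left(\begin{smallmatrix}1&-Y\\0&1\end{smallmatrix}\right)$ turns the operator of Step 1 into an invertible operator
$$
\begin{pmatrix}D&\Phi a\\a^*\Phi^*&H''\end{pmatrix}.
$$

\emph{Step 3.} This last operator is the Schur complement of the middle block in
$$
\begin{pmatrix}D&\Phi&0&0\\ \Phi^*&0&-1&0\\0&-1&0&a\\0&0&a^*&H''\end{pmatrix},
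$$
which acts on $\maE\oplus B^m\oplus(\Pi B)^m\oplus B^{l'}$. This matrix is odd, self-adjoint and invertible, and it has the required form with $k=2m+l'$.
\end{proof}

\section{Surgery on coverings}\label{SurgeryApp}

The geometry of the following proof is that of \cite{ADH}. We adapt it to $C^*$-algebra coefficients and to families.

Let $X$ be a spin $\Gamma$-manifold with invertible or empty boundary. Let $g_z$ be a continuous family of metrics over a closed ball, independent of $z$ near $\partial X$ and on finitely many flat balls. Let
$$
Q_z=(D_{g_z}\oplus0)+V_z\quad\text{on }\maE_X\oplus F,
$$
where $F$ is free and finitely generated, and $V_z$ is a continuous family of self-adjoint operators built from matrices and from bumps in these flat balls. We allow $F=0$ and $V_z=0$.

\begin{proposition}\label{Surgery}
Suppose that every $Q_z$ is invertible. Let $X'$ be obtained from $X$ by an interior spin surgery over $B\Gamma$ of codimension $q\geq2$, away from the flat balls. Then $X'$ has a family of metrics, unchanged near the boundary and on the flat balls, for which the corresponding operators $Q'_z$ are all invertible.
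\end{proposition}

\begin{proof}
Let $S\times D^q\subset X$ be the surgery datum. Let $x$ be the coordinate on $D^q$ and $r=|x|$. All estimates below are uniform in $z$ by compactness, and we omit $z$ from the notation.

After an isotopy, $g=g_S+dx^2$ at the points of $S\times\{0\}$. Interpolate between these two metrics on $\kappa\leq r\leq2\kappa$, so that the new metric equals $g_S+dx^2$ for $r\leq\kappa$. The change of metric is $O(\kappa)$, has bounded first derivatives, and is supported in a set of volume $O(\kappa^q)$. By the Kato and Sobolev inequalities, the resulting change of the Dirac operator tends to zero with $\kappa$, as a map from $H^1$ to $L^2$. So we may assume that $g=g_S+dx^2$ near $S$.

On $\hat X=X\smallsetminus S$, take a conformal metric $\hat g$ equal to $r^{-2}g$ near $S$ and to $g$ outside a slightly larger neighbourhood. It is complete, and near $S$ it is the Riemannian product
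$$
r^{-2}(g_S+dr^2)+g_{S^{q-1}}.
$$
The sphere $S^{q-1}$ carries the spin structure induced from $D^q$, and the covering is pulled back from the other factor. On any such product, the square of the Dirac operator is at least $(q-1)^2/4$. Hence the operator $\hat Q$ associated with $\hat g$ is Fredholm.

We claim that $\hat Q$ is invertible. Let $(\hat\psi,v)$ lie in the kernel of $\hat Q_\pi$. By conformal covariance, $\hat\psi$ corresponds to a spinor $\psi$ on $X\smallsetminus S$ such that $(\psi,v)$ solves $Q_\pi(\psi,v)=0$ there, and $\int|\psi|^2r^{-1}<\infty$ near $S$. In particular, $\psi$ is square integrable for $g$. If $\chi_\kappa$ is a cutoff at distance $\kappa$ from $S$, then
$$
\int|d\chi_\kappa|\,|\psi|\leq C\kappa^{q/2-1}\|\psi\|_{L^2(r<2\kappa)}\longrightarrow0,
$$
since $q\geq2$. So the equation holds weakly across $S$, and $(\psi,v)=0$. The claim follows from Lemma \ref{Kernel}.

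Now cut $\hat X$ at $r=\kappa^2$ and attach $D^{\dim S+1}\times S^{q-1}$, to obtain $X'$. Extend the metric of the first factor over the disc in any way, keeping the round metric on $S^{q-1}$. The spin structure and the covering extend over the handle $D^{\dim S+1}\times D^q$. So the bound $(q-1)^2/4$ holds on the whole region formed by $\{\kappa^2\leq r\leq2\kappa\}$ and the attached piece.

Choose $\chi_1+\chi_2=1$, with $\chi_1=1$ for $r\geq\kappa$ and on $F$, with $\chi_1$ supported in $r>\kappa^2$, and with $|d\chi_i|\leq C/|\log\kappa|$. The operator $V$ commutes with $\chi_1$ and is annihilated by $\chi_2$. Applying the invertibility of $\hat Q$ to $\chi_1u$ and the product bound to $\chi_2u$, we find
$$
\|u\|\leq\|\chi_1u\|+\|\chi_2u\|\leq C\|Q'_\pi u\|+\frac{C}{|\log\kappa|}\|u\|,
$$
with $C$ independent of $\kappa$ and $\pi$. So $Q'$ is invertible for small $\kappa$.
\end{proof}

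\begin{thebibliography}{99}

\bibitem{ADH} B. Ammann, M. Dahl and E. Humbert, \emph{Surgery and harmonic spinors}, Adv. Math. 220 (2009).

\bibitem{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

\bibitem{BD} C. B\"ar and M. Dahl, \emph{Surgery and the spectrum of the Dirac operator}, J. Reine Angew. Math. 552 (2002).

\bibitem{BR} M.-T. Benameur and I. Roy, \emph{The Higson-Roe exact sequence and $\ell^2$ eta invariants}, J. Funct. Anal. 268 (2015); arXiv:1409.2717.

\bibitem{Bla} B. Blackadar, \emph{$K$-theory for operator algebras}, second edition, Cambridge University Press, 1998.

\bibitem{Bug} L. Buggisch, \emph{The spectral flow theorem for families of twisted Dirac operators}, PhD thesis, M\"unster, 2019.

\bibitem{Bun} U. Bunke, \emph{A $K$-theoretic relative index theorem and Callias-type Dirac operators}, Math. Ann. 303 (1995).

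\bibitem{CG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss-Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem{Dahl} M. Dahl, \emph{On the space of metrics with invertible Dirac operator}, Comment. Math. Helv. 83 (2008).

\bibitem{DGr} M. Dahl and N. Gro\ss e, \emph{Invertible Dirac operators and handle attachments on manifolds with boundary}, J. Topol. Anal. 6 (2014).

\bibitem{DG1} R. Deeley and M. Goffeng, \emph{Realizing the analytic surgery group of Higson and Roe geometrically, part I: the geometric model}, J. Homotopy Relat. Struct. 12 (2017).

\bibitem{DG3} R. Deeley and M. Goffeng, \emph{Realizing the analytic surgery group of Higson and Roe geometrically, part III: higher invariants}, Math. Ann. 366 (2016).

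\bibitem{HPS} B. Hanke, D. Pape and T. Schick, \emph{Codimension two index obstructions to positive scalar curvature}, Ann. Inst. Fourier 65 (2015).

\bibitem{HR} N. Higson and J. Roe, \emph{$K$-homology, assembly and rigidity theorems for relative eta invariants}, Pure Appl. Math. Q. 6 (2010).

\bibitem{HH} M. Hopkins and M. Hovey, \emph{Spin cobordism determines real $K$-theory}, Math. Z. 210 (1992).

\bibitem{Kes} N. Keswani, \emph{Von Neumann eta-invariants and $C^*$-algebra $K$-theory}, J. London Math. Soc. 62 (2000).

\bibitem{LP} E. Leichtnam and P. Piazza, \emph{Dirac index classes and the noncommutative spectral flow}, J. Funct. Anal. 200 (2003).

\bibitem{OA1} OpenAI, \emph{A torsion-free counterexample to the Kadison-Kaplansky projection conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{An irrational-trace counterexample to reduced Baum-Connes}, preprint, 2026, github.com/openai/math.

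\bibitem{PS07} P. Piazza and T. Schick, \emph{Bordism, rho-invariants and the Baum-Connes conjecture}, J. Noncommut. Geom. 1 (2007).

\bibitem{PS14} P. Piazza and T. Schick, \emph{Rho-classes, index theory and Stolz' positive scalar curvature sequence}, J. Topol. 7 (2014).

\bibitem{PS16} P. Piazza and T. Schick, \emph{The surgery exact sequence, $K$-theory and the signature operator}, Ann. K-Theory 1 (2016).

\bibitem{Ram} M. Ramachandran, \emph{Von Neumann index theorems for manifolds with boundary}, J. Differential Geom. 38 (1993).

\bibitem{Roe} J. Roe, \emph{Paschke duality for real and graded $C^*$-algebras}, Q. J. Math. 55 (2004).

\bibitem{Sch} T. Schick, \emph{A counterexample to the (unstable) Gromov-Lawson-Rosenberg conjecture}, Topology 37 (1998).

\bibitem{Sto} S. Stolz, \emph{Positive scalar curvature metrics: existence and classification questions}, Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995.

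\bibitem{vD} A. Van Daele, \emph{$K$-theory for graded Banach algebras I}, Quart. J. Math. Oxford 39 (1988).

\bibitem{XY} Z. Xie and G. Yu, \emph{A relative higher index theorem, diffeomorphisms and positive scalar curvature}, Adv. Math. 250 (2014).

\bibitem{Zen} V. F. Zenobi, \emph{Adiabatic groupoid and secondary invariants in $K$-theory}, Adv. Math. 347 (2019).

\end{thebibliography}

\end{document}
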